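\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Distribution of Commutative and\\ Non-Commutative Rademacher Chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the tail of the distribution of a Rademacher chaos of any order, commutative or non-commutative, up to constants that depend only on the order. In the commutative case the formula extends to all independent symmetric random variables with a bounded moment of order greater than two. In particular, we solve the problem that Adamczak and Lata{\l}a left open for orders above three.

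\smallskip\noindent
{\it Subject classification: 60E15, 60B15, 46B09, 46L52.}
\end{abstract}

\section{Introduction}

Let $r_i$ be the Rademacher functions, that is, independent symmetric random signs. Khintchine's inequality bounds the $L_p$ norm of $\sum a_ir_i$ by $\sqrt p\,|a|$, where $|a|$ is the Euclidean norm. For many sequences this is far from the truth. The right quantity is the $K$-functional
\[
K(a,t)=\inf\{\|a'\|_1+t|a''|:a'+a''=a\}
=\sup\{\ip ax:\|x\|_\infty\le1,\ |x|\le t\}.
\]
Montgomery-Smith \cite{Mo1} proved that for $p\ge2$
\begin{equation}\label{MS}
\Pr\Bigl(\sum a_ir_i>C\,K(a,\sqrt p)\Bigr)\le e^{-p},\qquad
\Pr\Bigl(\sum a_ir_i\ge C^{-1}K(a,\sqrt p)\Bigr)\ge e^{-Cp},
\end{equation}
and Hitczenko \cite{Hi} deduced that $\|\sum a_ir_i\|_p\approx K(a,\sqrt p)$. (We write $u\approx v$ for $C^{-1}u\le v\le Cu$. The value of $C$ may change from line to line.)

The next question is to find the distribution of a Rademacher chaos, that is, of a polynomial of degree $k$ in the $r_i$. The analogue of Khintchine's inequality is Bonami's inequality \cite{Bo}, $\|S\|_p\le(p-1)^{k/2}\|S\|_2$, and again it is only an upper bound. By decoupling, it is enough to consider
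\begin{equation}\label{chaos}
S=\sum_{i_1,\dots,i_k}a_{i_1\dots i_k}X^1_{i_1}\cdots X^k_{i_k},
\end{equation}
where all the variables $X^j_i$ are independent. For Rademacher variables and $k=2$, Lata{\l}a \cite{L1} showed that
\[
\|S\|_p\approx
\sup\Bigl\{\sum a_{ij}x_iy_j:\|x\|_\infty,\|y\|_\infty\le1,\ |x|,|y|\le\sqrt p\Bigr\}
+K(u,\sqrt p)+K(v,\sqrt p),
\]
where $u$ and $v$ list the Euclidean norms of the rows and of the columns of $(a_{ij})$. His theorem covers all symmetric variables with log-concave tails. Later \cite{L2} he found the distribution of a Gaussian chaos of any order, in terms of norms indexed by the partitions of $\{1,\dots,k\}$.

Adamczak and Lata{\l}a \cite{AL} gave a common extension of these two formulae to log-concave tails and arbitrary $k$. They proved the lower bound in general. They proved the upper bound for $k\le3$, and for all $k$ when the variables are exponential. There are also results for log-convex tails by Kolesko and Lata{\l}a \cite{KL}, and for $k=2$ and regularly growing moments by Meller \cite{Me}. As far as we know, the upper bound for $k\ge4$ has remained open, even for Rademacher variables.

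In another direction, Fourier analysis on compact groups leads one to replace the signs by random orthogonal matrices (see \cite{FR} and \cite{MP}). Montgomery-Smith \cite{Mo2} extended \eqref{MS} to this setting. We know of no such formula for any order $k\ge2$.

\section{The Non-Commutative Rademacher Chaos}

We now give the formula for every order, in both settings. All sums are finite, and no constant depends on the number of terms or on the sizes of the matrices.

Let $M_d$ be the real $d\times d$ matrices, and let $H=\bigoplus_nM_{d_n}$ have the inner product
\[
\ip ax=\sum_nd_n\tr(a_n^*x_n)
\]
and the corresponding norm $|a|$. Put $\|a\|_1=\sum_nd_n\tr|a_n|$, and let $\|x\|_\infty$ be the largest of the operator norms of the $x_n$. Then $K(a,t)$ is defined as before. Let $\epsilon=(\epsilon_n)$, where the $\epsilon_n$ are independent and Haar distributed on the orthogonal groups $O_{d_n}$. A non-commutative Rademacher series is a random variable $\ip a\epsilon$. The results of Fig\`a-Talamanca and Rider \cite{FR} and of Montgomery-Smith (see \cite{Mo2}, Section~2) say that
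\begin{equation}\label{order1}
\E\exp\bigl(\ip a\epsilon^2/C|a|^2\bigr)\le2,
\qquad
\|\ip a\epsilon\|_p\approx K(a,\sqrt p).
\end{equation}
A non-commutative Rademacher chaos of order $k$ is a random variable
\[
S_\epsilon=\ip A{\epsilon^1\otimes\dots\otimes\epsilon^k},
\]
where $A\in H^{\otimes k}$ and the $\epsilon^j$ are independent copies of $\epsilon$. If every $d_n$ is $1$, this is \eqref{chaos} for Rademacher variables.

For $J\subset\{1,\dots,k\}$ let $H_J$ be the tensor product of the copies of $H$ with indices in $J$. Given vectors $y^j$, we write $y^J=\bigotimes_{j\in J}y^j$. If $I\subset J$, $a\in H_J$ and $z\in H_I$, then $a(z)\in H_{J\setminus I}$ denotes the contraction of $a$ with $z$.

A \emph{block} is a set $J$ with a distinguished element $s$, its \emph{leader}. We put $J'=J\setminus\{s\}$. Choosing an orthonormal basis in each copy of $H$ with index in $J'$, we may regard $x\in H_J$ as an array of elements $x_\alpha\in H$, where $\alpha=(\alpha_j)_{j\in J'}$. For $I\subset J'$, let $x^{[I]}$ be the matrix with entries $x_\alpha$ whose rows are indexed by $(\alpha_j)_{j\in I}$ and whose columns are indexed by $(\alpha_j)_{j\in J'\setminus I}$. For each $n$ this gives a matrix made of $d_n\times d_n$ pieces, and $\|x^{[I]}\|_\infty$ denotes the largest of the operator norms of these matrices. Define
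\[
D_J(p)=\bigl\{x\in H_J:|x|^2\le p,\ \|x^{[I]}\|_\infty\le1\text{ for all }I\subset J'\bigr\},
\]
and
\begin{equation}\label{formula}
[A]_p=\max_{\mathcal J}\ \sup\Bigl\{\Bigl\langle A,\bigotimes_{J\in\mathcal J}x_J\Bigr\rangle:x_J\in D_J(p)\Bigr\}.
\end{equation}
The maximum is over all partitions $\mathcal J$ of $\{1,\dots,k\}$ into blocks, with all choices of leaders. For $k=1$ this is $K(A,\sqrt p)$. For $k=0$ we agree that $[A]_p=|A|$.

\begin{theorem}\label{main}
For all $p\ge2$ we have $\|S_\epsilon\|_p\approx[A]_p$, and
\begin{itemize}
\item[\rm i)] $\Pr(|S_\epsilon|>C\,[A]_p)\le e^{-p}$,
\item[\rm ii)] $\Pr(|S_\epsilon|\ge C^{-1}[A]_p)\ge e^{-Cp}$.
\end{itemize}
The constants depend only on $k$.
\end{theorem}

The row and column conditions, $I=\emptyset$ and $I=J'$, would not be enough. For example, let $A=\sum_{i,j\le d}e_{ij}\otimes e_i\otimes e_j$, where the $e_{ij}$ are the matrix units of a summand $M_d$, and the $e_i$ are the units of $d$ summands $M_1$. Then $|S_\epsilon|\le d^2$. But $x=A/\sqrt d$ satisfies these two conditions, with $|x|^2=d^2$ and $\ip Ax=d^{5/2}$.

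In the commutative case we can go well beyond signs. Let $H=\R^n$, and let $X^j=(X^j_i)_i$, where the $X^j_i$ are independent symmetric variables of variance one. Set
\[
N^j_i(u)=-\log\Pr(|X^j_i|\ge u),\qquad
\hat N^j_i(u)=\begin{cases}u^2&\text{if }0\le u\le1,\\
\max\{1,N^j_i(u)\}&\text{if }u>1.\end{cases}
\]
If $J$ has leader $s$, regard $x\in H_J$ as a sequence of vectors $x_i\in H_{J'}$, and now let
\[
D_J(p)=\Bigl\{x\in H_J:\sum_i\hat N^s_i(|x_i|)\le p\Bigr\}.
\]
Define $[A]_p$ by \eqref{formula} with these sets. For Rademacher variables the two definitions agree.

\begin{theorem}\label{scalar}
Suppose that $\E|X^j_i|^q\le M$ for all $i$ and $j$, where $q>2$. Let $S=\ip A{X^1\otimes\dots\otimes X^k}$. Then for all $p\ge2$
\begin{itemize}
\item[\rm i)] $\Pr(|S|>C\,[A]_{Cp})\le e^{-p}$,
\item[\rm ii)] $\Pr(|S|\ge C^{-1}[A]_p)\ge e^{-Cp}$.
\end{itemize}
The constants depend only on $k$, $q$ and $M$.
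\end{theorem}

No regularity of the tails is assumed, and they may decay like a power. The theorem fails for $q=2$, already when $k=1$. Indeed, let $|X_i|$ equal $\sqrt n$ with probability $1/n$ and vanish otherwise, and let $a_i=1/\sqrt n$. For fixed $p$ and large $n$ we have $[a]_p=\sqrt p$, whereas $S$ tends in law to a symmetrized Poisson variable, which is not subgaussian.

\begin{corollary}\label{moments}
In Theorem~\ref{scalar}, suppose also that $N^j_i(\kappa u)\ge2N^j_i(u)$ for all $u\ge1$, where $\kappa\ge1$. Then $\|S\|_p\approx[A]_p$ for all $p\ge2$, with constants that may also depend on $\kappa$. For variables with log-concave tails this holds with constants depending only on $k$.
\end{corollary}

Apart from the normalization of the variables, the last statement is the formula of \cite{AL} for every order.

We may also return to polynomials that are neither decoupled nor homogeneous. Let $X$ be either $\epsilon$ or a vector as in Theorem~\ref{scalar}. A polynomial of degree at most $k$ and mean zero that is affine in each of the independent components of $X$ has the form
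\[
P=\sum_{j=1}^kP_j,\qquad P_j=\ip{A_j}{X^{\otimes j}}.
\]
Here $A_j$ is a symmetric tensor whose entries vanish when two indices belong to the same component.

\begin{corollary}\label{poly}
Put $[P]_p=\max_j[A_j]_p$. For all $p\ge2$,
\[
\Pr(|P|>C\,[P]_{Cp})\le e^{-p},\qquad
\Pr(|P|\ge C^{-1}[P]_p)\ge e^{-Cp}.
\]
\end{corollary}

In particular, this gives the distribution of every function of degree $k$ on the discrete cube.

The upper bounds are proved by integrating out one variable at a time. At each step we have to bound a supremum over tensors. We write each tensor as the mean of a probability measure of relative entropy at most $Cp$, and apply the variational formula for entropy. This is the PAC-Bayesian method, as used by Catoni and Giulini \cite{CG}, who also combine it with truncation. Aden-Ali \cite{Ad} used it to give a short proof of Lata{\l}a's Gaussian theorem, and that argument is the closest to ours. (For another recent use of information theory on Rademacher processes, see \cite{LZ}.)

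The work lies in choosing the measures, because adding independent Gaussian noise to the entries of a tensor is not sufficient for either theorem. For Theorem~\ref{main} we use a noise that is itself an elementary tensor, and we control the extra terms by Pisier's factorization theorem. Section~3 prepares this and Section~4 carries it out. For Theorem~\ref{scalar} we use a noise whose scale is random. That proof is in Section~5, and of the intervening material it needs only Lemma~\ref{entropy}.

\section{The Proof of Theorem 2.1 --- Part I}

We begin with the entropy inequality. Let $\mathrm{Ent}(\rho|\pi)=\int\log(d\rho/d\pi)\,d\rho$.

\begin{lemma}\label{entropy}
Let $X$ be a random vector and $\pi$ a probability measure. Let $F(y,X)$ be measurable, almost surely bounded in $y$, and such that $\E e^{F(y,X)}\le1$ for every $y$. Then there is a random variable $R\ge0$ with $\Pr(R>u)\le e^{-u}$ for $u\ge0$, such that almost surely
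\[
\int F(y,X)\,d\rho(y)\le\mathrm{Ent}(\rho|\pi)+R
\]
for all probability measures $\rho$ at once.
\end{lemma}

\begin{proof}
By Jensen's inequality, $\int F\,d\rho-\mathrm{Ent}(\rho|\pi)\le\log\int e^F\,d\pi$. Let $R$ be the positive part of the right hand side, and apply Markov's inequality.
\end{proof}

Until the end of Section~4 we fix $p\ge2$, and write $K(a)=K(a,\sqrt p)$ and $D_J=D_J(p)$. The letters $g,g^j,\tilde g^j$ denote independent standard Gaussian vectors in $H$. For a block $J$ we define a norm on $H_J$ by
\[
\|a\|_J=\bigl(\E K(a(g^{J'}))^2\bigr)^{1/2}.
\]
Our first aim is to show that $D_J$ is, up to constants, the dual unit ball. This is a form of the non-commutative Khintchine inequality of Lust-Piquard and Pisier \cite{LPP}. We use the truncation argument of Haagerup and Musat \cite{HM}, keeping track of the $L_2$ norm.

\begin{lemma}\label{lift}
Let $\mathcal M$ be a $C^*$-algebra with a finite positive trace $\tau$, and put $|x|^2=\tau(x^*x)$. Let $\xi=(\xi_\alpha)$ be a finite sequence of independent Rademacher variables, or of independent standard Gaussian variables. Suppose that $\Gamma=\sum x_\alpha^*x_\alpha$ and $\Gamma'=\sum x_\alpha x_\alpha^*$ have norm at most $1$. Then there is a continuous $\mathcal M$-valued function $b$ of $\xi$ with
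\[
\E(b\,\xi_\alpha)=x_\alpha,\qquad\sup\|b\|\le2,\qquad\E|b|^2\le4\sum|x_\alpha|^2.
\]
\end{lemma}

\begin{proof}
Let $y=\sum\xi_\alpha x_\alpha$ and $u_{\alpha\beta}=x_\alpha^*x_\beta$. Since $\E\xi_\alpha^4\le3$ and $u^2+u^{*2}\le uu^*+u^*u$, we have
\begin{align*}
\E(y^*y)^2&=\Gamma^2+\sum_\alpha(\E\xi_\alpha^4-1)u_{\alpha\alpha}^2
+\sum_{\alpha\ne\beta}(u_{\alpha\beta}u_{\alpha\beta}^*+u_{\alpha\beta}^2)\\
&\le\Gamma^2+2\sum_\alpha x_\alpha^*\Gamma'x_\alpha\le3\Gamma.
\end{align*}
In the same way $\E(yy^*)^2\le3\Gamma'$. Put $b_0=y\,\phi(y^*y)$, where $\phi(t)=1/\max\{1,\sqrt t\}$, and put $z=y-b_0$. Then $\|b_0\|\le1$ and $\E|b_0|^2\le\sum|x_\alpha|^2$. As $(\sqrt t-1)_+\le t/4$,
\[
z^*z\le(y^*y)^2/16,\qquad zz^*\le(yy^*)^2/16.
\]
Let $w_\alpha=2\,\E(z\xi_\alpha)$. By Bessel's inequality, $\sum w_\alpha^*w_\alpha\le4\,\E z^*z\le\Gamma$, and likewise $\sum w_\alpha w_\alpha^*\le\Gamma'$. Thus $x_\alpha=\E(b_0\xi_\alpha)+w_\alpha/2$, where $(w_\alpha)$ again satisfies the hypothesis, and $\sum|w_\alpha|^2\le\sum|x_\alpha|^2$. Repeating the construction gives $b_1,b_2,\dots$, and we take $b=\sum2^{-m}b_m$.
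\end{proof}

To pass to several variables we follow Haagerup and Pisier \cite{HP}. Let $\mathcal L$ be the reduced $C^*$-algebra of a free group, with generators $\lambda_\alpha$ and canonical trace $\tau$. Proposition~1.1 of \cite{HP} says that for operators $c_\alpha$,
\begin{equation}\label{free}
\Bigl\|\sum c_\alpha\otimes\lambda_\alpha\Bigr\|
\le2\max\Bigl\{\Bigl\|\sum c_\alpha\otimes e_{\alpha1}\Bigr\|,\ \Bigl\|\sum c_\alpha\otimes e_{1\alpha}\Bigr\|\Bigr\}.
\end{equation}
Tensor products of $C^*$-algebras carry the minimal norm.

\begin{lemma}\label{dual}
For $a\in H_J$ we have $\|a\|_J\approx\sup\{\ip ax:x\in D_J\}$.
\end{lemma}

\begin{proof}
Let $r=|J'|$. Kahane's inequality (see \cite{LT}), applied in each variable, gives $\|a\|_J\le C\,\E K(a(g^{J'}))$. Choose a measurable $H$-valued function $b$ with $\|b\|_\infty\le1$, $|b|^2\le p$ and $\ip{a(g^{J'})}b=K(a(g^{J'}))$. Put $x=\E(b\otimes g^{J'})$, so that $\ip ax=\E K(a(g^{J'}))$. By Bessel's inequality, $|x|^2\le p$. The coordinates of $g^I$ form an orthonormal system, and so do those of $g^{J'\setminus I}$. The matrix $x^{[I]}$ is the compression between these two systems of the operator of multiplication by $b$. Hence $\|x^{[I]}\|_\infty\le1$, and $x\in D_J$.

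Conversely, let $x\in D_J$. The complexification of $H$ is a $C^*$-algebra with trace $\sum d_n\tr$. By $r$ applications of \eqref{free}, the element
\[
b=\sum_\alpha x_\alpha\otimes\lambda_{\alpha_1}\otimes\dots\otimes\lambda_{\alpha_r}
\]
has norm at most $2^r$, and its $L_2$ norm is $|x|$. We replace the $r$ copies of $\mathcal L$ by Gaussian vectors, one at a time. At a given stage $b$ is a bounded continuous function of the Gaussian vectors introduced so far. Take its coefficients $c_\alpha=(\Id\otimes\tau)(b\,(1\otimes\lambda_\alpha^*))$ with respect to the next copy of $\mathcal L$. By Bessel's inequality,
\[
\sum c_\alpha^*c_\alpha\le(\Id\otimes\tau)(b^*b),\qquad
\sum c_\alpha c_\alpha^*\le(\Id\otimes\tau)(bb^*).
\]
Apply Lemma~\ref{lift}, after scaling, in the algebra of bounded continuous functions with values in the remaining factors, whose trace includes the expectation. It gives a function of a new Gaussian vector that has the same coefficients $c_\alpha$. The norm and the $L_2$ norm have at most doubled.

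After $r$ steps, and after taking real parts of the matrix entries, we have an $H$-valued function $b$ with
\[
\E(b\otimes g^{J'})=x,\qquad\|b\|_\infty\le4^r,\qquad\E|b|^2\le4^rp.
\]
Therefore
\[
\ip ax=\E\ip{a(g^{J'})}b
\le\E\bigl[K(a(g^{J'}))\,(\|b\|_\infty+|b|/\sqrt p)\bigr]\le2\cdot4^r\|a\|_J.\qedhere
\]
\end{proof}

Recall that a normed space has cotype $2$ with constant $c$ if $\sum\|a_\alpha\|^2\le c^2\,\E\|\sum r_\alpha a_\alpha\|^2$ for all finite sequences. This property passes from $F$ to $L_2(F)$ and to subspaces, with the same constant.

\begin{lemma}\label{cotype}
The spaces $(H,K)$ and $(H_J,\|\cdot\|_J)$ have cotype $2$ with constant $4$.
\end{lemma}

\begin{proof}
Given $a_\alpha\in H$, choose $x_\alpha$ with $\|x_\alpha\|_\infty\le1$, $|x_\alpha|^2\le p$ and $\ip{a_\alpha}{x_\alpha}=K(a_\alpha)$. Let $\sum t_\alpha^2=1$, and apply Lemma~\ref{lift} to the elements $t_\alpha x_\alpha$, with Rademacher variables. As in the last display,
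\[
\sum t_\alpha K(a_\alpha)=\E\Bigl\langle\sum r_\alpha a_\alpha,b\Bigr\rangle
\le4\Bigl(\E K\Bigl(\sum r_\alpha a_\alpha\Bigr)^2\Bigr)^{1/2}.
\]
Now maximize over $(t_\alpha)$. The second space embeds isometrically in $L_2(H,K)$.
\end{proof}

We draw two consequences. The first compares Gaussian and orthogonal matrices. Results of this kind are in \cite{MP}, and the splitting in the proof is also used in \cite{Mo2}.

\begin{lemma}\label{haar}
Let $F$ have cotype $2$ with constant $4$, and let $T:H\to F$ be linear. Then $\|Tg\|_{L_2(F)}\le C\,\|T\epsilon\|_{L_2(F)}$.
\end{lemma}

\begin{proof}
We have $g=(G_n)$, where the entries of $G_n$ have variance $1/d_n$. It is standard that $\E\|G_n\|_\infty^4\le C$. Write $G_n=G_n'+G_n''$, where $G_n'$ equals $G_n$ if $\|G_n\|_\infty\le t$ and is zero otherwise. By invariance under signed permutations of rows and columns, $G_n''$ has the same covariance as $\delta_nG_n$, for a number $\delta_n\ge0$ with $\delta_n^2\le\E\|G_n''\|_\infty^2\le C/t^2$.

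Apply the cotype inequality to $m$ independent copies of the symmetric vector $TG''$, and let $m\to\infty$. The central limit theorem and the contraction principle give
\[
\|TG''\|_{L_2(F)}\le4\,\|T(\delta_nG_n)_n\|_{L_2(F)}\le(C/t)\,\|Tg\|_{L_2(F)}.
\]
For a large enough absolute constant $t$ it follows that $\|Tg\|_{L_2(F)}\le2\|TG'\|_{L_2(F)}$. Finally, $(G_n')$ has the same law as $(\epsilon_nG_n')$, with $\epsilon$ independent of $g$, and $G_n'/t$ lies in the convex hull of $O_{d_n}$. Hence $\|TG'\|_{L_2(F)}\le t\,\|T\epsilon\|_{L_2(F)}$.
\end{proof}

The second consequence uses the following theorem of Pisier (\cite{P}, Theorem~4.1).

\begin{theorem}\label{pisier}
Let $E$ be finite dimensional, and let $E$ and $F$ have cotype $2$ with constant $4$. Every linear map $T:E^*\to F$ factors as $T=UV$ through a Hilbert space, with $\|U\|\,\|V\|\le C\,\|T\|$ for an absolute constant $C$.
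\end{theorem}

If $x\in D_J$ and $I\subset J'$, the random tensor $x(g^I)$ need not lie in a fixed multiple of $D_{J\setminus I}$, even with positive probability bounded below. (The block $J\setminus I$ keeps the leader of $J$.) The next lemma shows that maps into spaces of cotype $2$ behave as if it did.

\begin{lemma}\label{contract}
Let $x\in D_J$ and $I\subset J'$. Let $F$ have cotype $2$ with constant $4$, and let $T:H_{J\setminus I}\to F$ be linear. Then
\[
\|T(x(g^I))\|_{L_2(F)}\le C\sup\{\|Tz\|:z\in D_{J\setminus I}\}.
\]
\end{lemma}

\begin{proof}
Let $E=(H_{J\setminus I},\|\cdot\|_{J\setminus I})$. By Lemma~\ref{dual}, the supremum is equivalent to the norm of $T:E^*\to F$. The map $a\mapsto a(g^I)$ embeds $(H_J,\|\cdot\|_J)$ isometrically in $L_2(E)$. By Lemma~\ref{dual} and the Hahn--Banach theorem, there is $b\in L_2(E^*)$ of norm at most $C$ with $x=\E(b\otimes g^I)$. This means that $x(g^I)=\Pi b$, where $\Pi$ is the orthogonal projection of $L_2$ onto the span of the coordinates of $g^I$. Factor $T=UV$ by Lemma~\ref{cotype} and Theorem~\ref{pisier}. Since $\Pi$ is a contraction on functions with values in a Hilbert space,
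\[
\|T\Pi b\|_{L_2(F)}\le\|U\|\,\|\Pi Vb\|_{L_2}\le\|U\|\,\|V\|\,\|b\|_{L_2(E^*)}.\qedhere
\]
\end{proof}

\section{The Proof of Theorem 2.1 --- Part II}

We start with the lower bound for the moments.

\begin{proposition}\label{lower}
We have $[A]_p\le C\,\|S_\epsilon\|_p$.
\end{proposition}

\begin{proof}
Let $J$ be a block, $a\in H_J$ and $x\in D_J$. Use Lemma~\ref{dual}, then Lemma~\ref{haar} for each index in $J'$, and then \eqref{order1} for the leader. We obtain
\[
|\ip ax|\le C\,\|a\|_J\le C\,\|K(a(\epsilon^{J'}))\|_2\le C\,\|\ip a{\epsilon^J}\|_p.
\]
By Fubini's theorem we may therefore replace the factors $x_J$ in \eqref{formula} by $\epsilon^J$, one after another, losing a constant factor in the $L_p$ norm each time.
\end{proof}

For the upper bound, let $0\le m<k$ and $B\in H^{\otimes(m+1)}$. Let $\mathcal J$ be a partition of $\{1,\dots,m\}$ into blocks, and let $x=\bigotimes x_J$ with $x_J\in D_J$. For each block $J$, with leader $s$, define random vectors
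\[
y^j=g^j\quad(j\in J'),\qquad y^s=g^s+x_J(g^{J'}).
\]
Let $y=y^1\otimes\dots\otimes y^m$. Let $\rho_x$ be the law of $(y^1,\dots,y^m)$, and let $\pi$ be the standard Gaussian measure on $H^m$. Different blocks are independent, and given the other vectors each leader is a translate of a standard Gaussian vector. Hence
\begin{equation}\label{noise}
\E y=x,\qquad\mathrm{Ent}(\rho_x|\pi)=\tfrac12\sum_J|x_J|^2\le kp.
\end{equation}

\begin{proposition}\label{size}
We have $\bigl(\E K(B(y))^2\bigr)^{1/2}\le C\,[B]_p$.
\end{proposition}

\begin{proof}
Since $y^J=g^J+x_J(g^{J'})\otimes g^{J'}$, the tensor $y$ is a sum of terms indexed by the subsets $\mathcal K\subset\mathcal J$, where $\mathcal K$ consists of the blocks for which the second summand is chosen. Fix $\mathcal K$. If $J\in\mathcal K$ and $j\in J'$, the term is a linear function of $g^j\otimes g^j$. For any linear map $L$ into a normed space,
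\begin{equation}\label{decouple}
\|L(g\otimes g)\|_{L_2}\le\|L(\E\,g\otimes g)\|+2\,\|L(\tilde g\otimes g)\|_{L_2}.
\end{equation}
This follows from Jensen's inequality, because $g\otimes g-\tilde g\otimes\tilde g$ has the same law as $g\otimes\tilde g+\tilde g\otimes g$.

Apply \eqref{decouple} for each such $j$, the normed space being $L_2$ of the other variables with values in $(H,K)$. The first term on the right contracts the index $j$ of $x_J$ with the index $j$ of $B$. The second term inserts $\tilde g^j$ into $x_J$ and $g^j$ into $B$. We are left with a bounded number of terms, each of which is described by $\mathcal K$ and by the sets $I_J\subset J'$ on which the second alternative is taken. Let
\[
J^*=\{m+1\}\cup\bigcup_{J\notin\mathcal K}J\cup\bigcup_{J\in\mathcal K}I_J,
\]
with leader $m+1$. When we integrate over the vectors $g^j$, the term becomes
\[
\Bigl(\E\,\Bigl\|B\Bigl(\bigotimes_{J\in\mathcal K}x_J(\tilde g^{I_J})\Bigr)\Bigr\|_{J^*}^2\Bigr)^{1/2}.
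\]
Now apply Lemma~\ref{contract} to the blocks of $\mathcal K$ in turn. Each time, $F$ is $L_2$ of the remaining Gaussian vectors with values in $(H_{J^*},\|\cdot\|_{J^*})$. The term is then at most
\[
C\sup\Bigl\{\Bigl\|B\Bigl(\bigotimes_{J\in\mathcal K}z_J\Bigr)\Bigr\|_{J^*}:z_J\in D_{J\setminus I_J}\Bigr\}.
\]
The blocks $J\setminus I_J$, for $J\in\mathcal K$, together with $J^*$, partition $\{1,\dots,m+1\}$. By Lemma~\ref{dual}, this is at most $C\,[B]_p$.
\end{proof}

We can now integrate out one variable.

\begin{proposition}\label{step}
For $B\in H^{\otimes(m+1)}$ we have $\bigl\|\,[B(\epsilon^{m+1})]_p\,\bigr\|_p\le C\,[B]_p$.
\end{proposition}

\begin{proof}
Write $\epsilon=\epsilon^{m+1}$. For $a\in H$ let $Q(a)=|\ip a\epsilon|/K(a)$, with $Q(0)=0$. If $a=a'+a''$ is an optimal splitting for $K(a)$, then
\[
Q(a)\le1+\frac{|\ip{a''}\epsilon|}{\sqrt p\,|a''|},
\]
the last term being absent if $a''=0$. By \eqref{order1}, there are absolute constants $c_1,c_2>0$ such that $\E\exp(c_1pQ(a)^2-c_2p)\le1$ for all $a$.

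Apply Lemma~\ref{entropy} to $F=c_1pQ(B(y))^2-c_2p$. By \eqref{noise}, almost surely
\[
\int Q(B(y))^2\,d\rho_x\le C(1+R/p)
\]
for all $\mathcal J$ and all $x$. By \eqref{noise}, the Cauchy--Schwarz inequality and Proposition~\ref{size},
\[
|\ip{B(\epsilon)}x|=\Bigl|\int\ip{B(y)}\epsilon\,d\rho_x\Bigr|
\le\int Q(B(y))\,K(B(y))\,d\rho_x\le C(1+R/p)^{1/2}[B]_p.
\]
Take the supremum over $\mathcal J$ and $x$, and note that $\|R\|_p\le p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Theta_m=[A(\epsilon^{m+1}\otimes\dots\otimes\epsilon^k)]_p$, so that $\Theta_0=|S_\epsilon|$ and $\Theta_k=[A]_p$. Proposition~\ref{step}, applied conditionally on $\epsilon^{m+2},\dots,\epsilon^k$, gives $\|\Theta_m\|_p\le C\|\Theta_{m+1}\|_p$. With Proposition~\ref{lower}, this proves that $\|S_\epsilon\|_p\approx[A]_p$.

Part (i) follows from Markov's inequality. Since $D_J(2p)\subset\sqrt2\,D_J(p)$, we have $\|S_\epsilon\|_{2p}\le C\|S_\epsilon\|_p$. Part (ii) follows from the Paley--Zygmund inequality applied to $|S_\epsilon|^p$.
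\end{proof}

\section{The Proof of Theorem 2.2}

In this section $D_J(p)$ is defined by the functions $\hat N^s_i$, and constants depend on $k$, $q$ and $M$. We need a standard comparison of moments.

\begin{lemma}\label{PZ}
Let $\xi^1,\dots,\xi^m$, where $m\le k$, be independent symmetric random vectors such that $\|\ip a{\xi^j}\|_q\le C\|\ip a{\xi^j}\|_2$ for all $a$. Let $Z$ take values in a Euclidean space and be affine in each $\xi^j$. Then
\[
\E|Z|\ge C^{-1}\|Z\|_2,\qquad\E\min\{1,|Z|^2\}\ge C^{-1}\min\{1,\E|Z|^2\}.
\]
\end{lemma}

\begin{proof}
The inequality $\|Z\|_q\le C\|Z\|_2$ is clear when $m=1$ and $Z$ is real. It extends to several variables and to Euclidean values by Minkowski's integral inequality. By the Paley--Zygmund argument, $\Pr(|Z|\ge\frac12\|Z\|_2)\ge C^{-1}$, and both statements follow.
\end{proof}

For independent symmetric variables $\eta_i$, Khintchine's inequality gives $\|\sum\eta_i\|_q^2\le q\sum\|\eta_i\|_q^2$. This verifies the hypothesis of the lemma for all the vectors used below.

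\begin{proof}[Proof of part \rm(ii)]
We claim that for a block $J$, $a\in H_J$ and $x\in D_J(p)$,
\begin{equation}\label{oneblock}
\Pr\bigl(|\ip a{X^J}|\ge C^{-1}|\ip ax|\bigr)\ge e^{-Cp}.
\end{equation}
Part (ii) follows by replacing the factors $x_J$ in \eqref{formula} by $X^J$ one at a time, and applying \eqref{oneblock} conditionally on the blocks already replaced.

Write $X_i$ for the variables of the leader, $Y_i=\ip{a_i}{X^{J'}}$ and $u_i=|x_i|$. Then $\ip a{X^J}=\sum X_iY_i$, and $|\ip ax|\le\Sigma$, where $\Sigma=\sum u_i|a_i|$. Let $\Lambda=\{i:u_i>1\}$ and
\[
T=\sum_{i\in\Lambda}u_i|Y_i|+\sum_{i\notin\Lambda}u_i|X_iY_i|.
\]
We have $\|T\|_2\le\Sigma$, and $\E T\ge C^{-1}\Sigma$ by Lemma~\ref{PZ}. Hence $\Pr(T\ge C^{-1}\Sigma)\ge C^{-1}$. Condition on all the $Y_i$, and on $|X_i|$ for $i\notin\Lambda$. With probability at least $\prod_{i\in\Lambda}\frac12e^{-N_i(u_i)}\ge e^{-2p}$, we have $X_iY_i\ge u_i|Y_i|$ for all $i\in\Lambda$. Independently of this, by \eqref{MS},
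\[
\sum_{i\notin\Lambda}X_iY_i\ge C^{-1}\sum_{i\notin\Lambda}u_i|X_iY_i|
\]
with probability at least $e^{-Cp}$. This proves \eqref{oneblock}.
\end{proof}

For part (i) we again let $0\le m<k$ and $B\in H^{\otimes(m+1)}$, and fix a partition $\mathcal J$ of $\{1,\dots,m\}$ into blocks. For each block $J$, with leader $s$, and each $i$, let $V_{J,i}$ be a random variable with
\[
\Pr(V_{J,i}=2^h)=2^{-h}\Pr(|X^s_i|\ge2^{h-1})\qquad(h=1,2,\dots),
\]
the remaining mass being at $1$. Then $\E V_{J,i}^q\le1+2^qM$. Let $g_{J,i}$ be a standard Gaussian vector in $H_{J'}$. All of these are independent. Let $\pi$ be the joint law of the pairs $(V_{J,i},y_{J,i})$, where $y_{J,i}=V_{J,i}g_{J,i}$.

Given $x=\bigotimes x_J$ with $x_J\in D_J(p)$, we define $\rho_x$ by making two changes. If $|x_{J,i}|>1$, we make $V_{J,i}$ equal to the constant $2^h$ for which $2^{h-1}<|x_{J,i}|\le2^h$. And in all cases we put
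\[
y_{J,i}=x_{J,i}+V_{J,i}g_{J,i}.
\]
If $|x_{J,i}|\le1$, the pair contributes at most $|x_{J,i}|^2/2$ to the relative entropy. Otherwise it contributes at most $h\log2+N^s_i(|x_{J,i}|)+\frac12$. Chebyshev's inequality gives $N^s_i(u)\ge2\log u$, and so in either case the contribution is at most $C\hat N^s_i(|x_{J,i}|)$. Therefore
\begin{equation}\label{ent2}
\mathrm{Ent}(\rho_x|\pi)\le Cp.
\end{equation}

Put $y_J=(y_{J,i})_i\in H_J$, and let $Z_l$ be the $l$th coordinate of $B(\bigotimes y_J)\in H$. Write $\E_x$ for integration with respect to $\rho_x$, and put $\sigma_l^2=\E_xZ_l^2$. Then $\E_xZ_l=B(x)_l$. Also, Lemma~\ref{PZ} applies to $Z_l$ as a function of the vectors $y_J-x_J$.

\begin{lemma}\label{variance}
If $[B]_p=p$, then $\sum_l\min\{1,\sigma_l^2\}\le Cp$ for every $x$.
\end{lemma}

\begin{proof}
For a vector $v$, let $vv^*$ denote the associated operator of rank one. Let $w_J=(r_{J,i}|x_{J,i}|)_i$, with independent signs $r_{J,i}$, so that $w_J\in D_{\{s\}}(p)$. Since $\E_xV_{J,i}^2\le C(1+|x_{J,i}|^2)$, we have the inequality
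\[
\E_x\,y_Jy_J^*\le C\bigl(x_Jx_J^*+\Id+(\E w_Jw_J^*)\otimes\Id\bigr)
\]
between positive operators on $H_J$. Take the tensor product over $J$ and expand. This bounds $\sigma_l^2$ by $C$ times a sum of at most $3^k$ terms of the form $\E|B(z)_l|^2$. Here $z$ is a tensor product to which each block contributes $x_J$, or nothing, or $w_J$, and $B(z)_l$ is the part of $B(z)$ whose last index is $l$.

Fix such a term and a choice of the signs. Put $u_l=\min\{1,|B(z)_l|\}$ and $U=\sum u_l^2$. The indices not used by $z$ form a block with leader $m+1$. If $U>p$, give this block the tensor whose $l$th part has the direction of $B(z)_l$ and length $u_l\sqrt{p/U}$. This is admissible in \eqref{formula}, and shows that $[B]_p\ge\sqrt{pU}>p$. Hence $U\le p$. By Lemma~\ref{PZ}, applied to the signs,
\[
\sum_l\min\{1,\E|B(z)_l|^2\}\le C\,\E U\le Cp.
\]
It remains to add up the terms, using the subadditivity of $t\mapsto\min\{1,t\}$.
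\end{proof}

\begin{proposition}\label{step2}
For $B\in H^{\otimes(m+1)}$ we have $\Pr\bigl([B(X^{m+1})]_p>C\,[B]_{Cp}\bigr)\le Ce^{-p}$.
\end{proposition}

\begin{proof}
We drop the superscript $m+1$, and we may suppose that $[B]_p=p$. There are boundedly many partitions, and $X$ is symmetric. So it is enough to fix $\mathcal J$, and to show that with probability at least $1-2e^{-p}$ we have $\ip{B(x)}X\le C[B]_{Cp}$ for all $x$.

Let $\psi(u)$ be the point of $[-1,1]$ nearest to $u$, and put $W_l=\psi(X_lZ_l)$. We use the two functions
\[
F_1=\sum_l\bigl(W_l-\tfrac12W_l^2\bigr),\qquad
F_2=\sum_l\bigl(\delta L_lW_l^2-c_1\psi(Z_l)^2\bigr),
\]
where $L_l=1+N_l(|X_l|)$ and $\delta=\frac12-\frac1q$. Fix the numbers $Z_l$. Since $W_l$ is symmetric and $\cosh w\le e^{w^2/2}$, we have $\E e^{F_1}\le1$. By the definition of $N_l$ we have $\Pr(N_l(|X_l|)\ge v)\le e^{-v}$. Thus H\"older's inequality, with exponents $q/2$ and $1/(2\delta)$, gives a constant $c_1$ such that
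\[
\E\bigl(\max\{1,X_l^2\}\,e^{\delta L_l}\bigr)\le c_1.
\]
Now $W_l^2\le1$ and $W_l^2\le\psi(Z_l)^2\max\{1,X_l^2\}$. By convexity,
\[
\E e^{\delta L_lW_l^2}\le1+\E(W_l^2e^{\delta L_l})\le1+c_1\psi(Z_l)^2.
\]
Hence $\E e^{F_2}\le1$.

Apply Lemma~\ref{entropy} to $F_2$ and then to $F_1$. We use \eqref{ent2}, and the bound $\sum_l\E_x\psi(Z_l)^2\le Cp$ that follows from Lemma~\ref{variance}. We find that with probability at least $1-2e^{-p}$, for all $x$,
\begin{equation}\label{event}
\sum_lL_l\,\E_xW_l^2\le Cp,\qquad\sum_l\E_xW_l\le Cp.
\end{equation}
Fix $X$ in this event, and fix $x$. By Lemma~\ref{PZ}, $\E_xW_l^2\ge C^{-1}\min\{1,X_l^2\sigma_l^2\}$. Let $\Lambda=\{l:|X_l|\sigma_l>1\}$. The first part of \eqref{event} gives
\[
|\Lambda|\le\sum_{l\in\Lambda}L_l\le Cp,\qquad\sum_{l\notin\Lambda}X_l^2\sigma_l^2\le Cp.
\]
Since $\hat N_l(|X_l|)\le L_l$, the restriction of $X$ to $\Lambda$ belongs to $D_{\{m+1\}}(Cp)$. Therefore
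\[
\sum_{l\in\Lambda}X_lB(x)_l\le[B]_{Cp}.
\]
For the other coordinates we use $|u-\psi(u)|\le u^2$ and $|W_l|\le1$:
\[
\sum_{l\notin\Lambda}X_lB(x)_l=\sum_{l\notin\Lambda}\E_x(X_lZ_l)
\le\sum_l\E_xW_l+|\Lambda|+\sum_{l\notin\Lambda}X_l^2\sigma_l^2\le Cp.
\]
As $p=[B]_p\le[B]_{Cp}$, the result follows.
\end{proof}

\begin{proof}[Proof of part \rm(i)]
Let $C\ge1$ be the constant of Proposition~\ref{step2}, and put
\[
\Theta_m=[A(X^{m+1}\otimes\dots\otimes X^k)]_{C^mp}.
\]
Conditioning on $X^{m+2},\dots,X^k$, we obtain $\Pr(\Theta_m>C\Theta_{m+1})\le Ce^{-p}$. Hence
\[
\Pr\bigl(|S|>C^k[A]_{C^kp}\bigr)\le kCe^{-p}.
\]
Replacing $p$ by a constant multiple of itself removes the factor $kC$.
\end{proof}

\section{The Proofs of the Corollaries}

\begin{proof}[Proof of Corollary~\ref{moments}]
Let $\kappa'=\max\{6,2\kappa\}$. We claim that each function $\hat N=\hat N^j_i$ satisfies $\hat N(u/\kappa')\le\hat N(u)/2$. If $u\le\kappa'/2$, the left hand side is at most $\frac14\min\{u^2,1\}$. If $u>\kappa'/2$, it is at most $\max\{1,N(u/\kappa)\}$, and this is at most $N(u)/2$ because $N(u)\ge2\log u\ge2$.

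It follows that $D_J(2p)\subset\kappa'D_J(p)$, and so $[A]_{tp}\le Ct^C[A]_p$ for $t\ge1$. By part (i) of Theorem~\ref{scalar}, $\Pr(|S|>Ct^C[A]_p)\le e^{-tp}$. Integrating gives $\|S\|_p\le C[A]_p$, and part (ii) gives the converse.

If the tails are log-concave, then $N$ is convex and $N(0)=0$. So we may take $\kappa=2$. Also $N(u)\ge u\log2$ for $u\ge2$, and so the fourth moments are bounded by an absolute constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{poly}]
Let $\tilde P_j=\ip{A_j}{X^1\otimes\dots\otimes X^j}$, with independent copies of $X$. The decoupling theorem of de la Pe\~na and Montgomery-Smith \cite{dPM} gives $\Pr(|P_j|\ge t)\le C\Pr(C|\tilde P_j|\ge t)$ for all $t>0$, and the same inequality with $P_j$ and $\tilde P_j$ exchanged. By Theorem~\ref{main} or Theorem~\ref{scalar}, the corollary therefore holds with $\max_j|P_j|$ in place of $|P|$. Since $|P|\le k\max_j|P_j|$, it remains to show that
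\begin{equation}\label{separate}
\Pr\bigl(\max_j|P_j|\ge t\bigr)\le C\Pr(C|P|\ge t).
\end{equation}
Multiply the components of $X$ by independent signs of mean $\theta$, where $0<\theta\le\frac12$, and let $P^\theta$ be the new value of $P$. It has the same law as $P$. Given $X$, it is a polynomial of degree at most $k$ in the signs, with mean $\sum_j\theta^jP_j$. By hypercontractivity for biased signs (\cite{OD}, Chapter~10), its conditional $L_4$ and $L_2$ norms are equivalent. Hence $|P^\theta|\ge\frac12|\sum_j\theta^jP_j|$ with conditional probability at least $C^{-1}$. Fix $k$ distinct values of $\theta$. The Vandermonde matrix is invertible, and so for every $X$ one of these values satisfies $|\sum_j\theta^jP_j|\ge C^{-1}\max_j|P_j|$. Summing over the $k$ values gives \eqref{separate}.
\end{proof}

\end{document}
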